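# Soliton resolution for the intermediate long wave equation with arbitrary $L^2$ data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $L^2(\mathbb R)$ solution of the intermediate long wave equation splits, as $t\to\infty$, into solitons and a remainder that disperses. There is one soliton for each negative eigenvalue of the Lax operator. No smallness, additional decay or genericity is assumed. The proof uses the Jost–Pais identity of Killip, Vişan and Wu to construct Jost solutions whose bounds depend only on the $L^2$ norm.

## 1. Introduction

The intermediate long wave equation of depth $h$ is $q_t=-i\coth(hD)q_{xx}-h^{-1}q_x-2qq_x$, where $D=-i\partial_x$ and $q$ is real. The scaling $q\mapsto 2h\,q(4h^2t,2hx)$ reduces it to the case $h=\frac12$:
$$
q_t=i\Lambda(D)q-(q^2)_x,\qquad \Lambda(\xi)=\xi^2\coth(\xi/2)-2\xi. \tag{ILW}
$$
It is globally well posed in $L^2(\mathbb R)$ [IS, CLOP]. Its Lax operator is
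$$
L_q=f(D)-q,\qquad f(\zeta)=\zeta+e^{-\zeta}-1 .
$$
Its solitons [J] are $Q_\theta(x-c(\theta)t)$ for $0<\theta<\pi$, where
$$
Q_\theta(x)=\frac{2\theta\sin\theta}{\cosh 2\theta x+\cos\theta},\qquad c(\theta)=2(1-\theta\cot\theta).
$$
Substitution shows that $L_{Q_\theta}$ has the eigenfunction and eigenvalue
$$
\Big(\frac{\sin\theta}{\theta}\Big)^{ix}\operatorname{sech}\big(\theta(x-\tfrac i2)\big),\qquad \lambda(\theta)=\theta\cot\theta-1+\log\frac{\sin\theta}\theta. \tag{1.1}
$$
The function $\lambda$ is a decreasing bijection from $(0,\pi)$ onto $(-\infty,0)$.

Write $\|r\|_{\rm ul}=\sup_y\|r\|_{L^2(y,y+1)}$.

**Theorem 1.** *Let $q$ solve (ILW) with $q(0)=q_0\in L^2(\mathbb R)$. The negative eigenvalues of $L_{q_0}$ are simple. List them as $\lambda(\theta_1)<\lambda(\theta_2)<\cdots$, and let $N\in\{0,1,\dots,\infty\}$ be their number. Put $Q_j=Q_{\theta_j}$ and $c_j=c(\theta_j)$, with $Q_{N+1}=0$ if $N<\infty$.*

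*There are functions $x_j(t)=c_jt+O_j(t^{1/2})$, as $t\to+\infty$, with the following properties. For finite $J\le N$, set*
$$r_J(t)=q(t)-\sum_{j\le J}Q_j(\cdot-x_j(t)).$$

*(a) $\displaystyle\limsup_{t\to\infty}\|r_J(t)\|_{\rm ul}\le\|Q_{J+1}\|_\infty$.*

*(b) If $q_0\in H^1$, then $\displaystyle\limsup_{t\to\infty}\|r_J(t)\|_{\infty}\le\|Q_{J+1}\|_\infty$.*

*(c) For every $v>0$,*
$$\lim_{t\to\infty}\Big\|q(t)-\sum_{c_j\ge v}Q_j(\cdot-x_j(t))\Big\|_{L^2(x>vt)}=0 .$$

If $N<\infty$, the remainder $r_N$ therefore tends to zero. If $N=\infty$, then $\|Q_{J+1}\|_\infty\to0$ as $J\to\infty$. Negative times follow from the symmetry $q(-t,-x)$.

We note two consequences.

* Every solution with $q_0\in H^1$ and $q_0\le0$ tends to zero uniformly, since $L_{q_0}\ge0$.
* Solitons are asymptotically stable under $L^2$ perturbations. The theorem applied to $Q_\theta$ shows that $L_{Q_\theta}$ has just one negative eigenvalue. Hence, if $0<v<c(\theta)$ and $q_0$ is close to $Q_\theta$, the sum in (c) has one term, and $\theta_1$ is close to $\theta$.

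We do not obtain a decay rate or an asymptotic profile for the radiation.

**Previous results.** To our knowledge, soliton resolution for (ILW) was open even for small Schwartz data. Numerical evidence is given in [ACM]. Ifrim and Saut [IS] proved dispersive decay for small localized data over long but finite times. Muñoz, Ponce and Saut [MPS] proved decay in certain regions away from the solitons. Stability of $n$-solitons is studied in [St]. Perry and Wu [PW] developed the direct scattering transform, mostly for small data, and proved that the discrete spectrum is finite and simple for decaying data. They leave the inverse problem open.

For the Benjamin–Ono equation ($h=\infty$), Gassot, Gérard and Miller [GGM] proved soliton resolution for weighted data. Badreddine, Killip and Vişan [BKV] treated $L^2$ data on windows moving at constant speed; see also the preprint [SG]. The proofs in [GGM, BKV] rest on Gérard's explicit formula, for which no ILW analogue is known.

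**Method.** Killip, Vişan and Wu [KVW] observed that the identity $f(\zeta+2\pi i)=f(\zeta)+2\pi i$ makes two free resolvents differ, after conjugation, by an operator of rank one. They deduced that the transmission coefficient is a ratio of determinants.

We apply their formula to *half* of the potential. This gives renormalized Jost solutions for all $q\in L^2$, with Hardy space bounds depending only on $\|q\|_2$ (§3). It follows that every weak limit of translates of $q(t)$ is reflectionless (§§4–5). Such a limit has at most one negative eigenvalue (§7), so it is zero or a soliton (§6).

The idea that limits are reflectionless comes from Remling's theorem on right limits [R], extended by Kotani [K] to a class of KdV solutions. The use of determinant bounds for $L^2$ potentials goes back to Deift and Killip [DK]. In §5 we choose a scattering relation according to the sign of the derivative of the phase, as in the Deift–Zhou method. Section 8 uses the monotonicity method of Martel and Merle; see [KM].

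## 2. Preliminaries

All potentials are real. We write $\langle g,u\rangle=\int\bar gu$, and $|u\rangle\langle v|$ for the map $g\mapsto\langle v,g\rangle u$. Put $e_\zeta=e^{i\zeta x}$, $Y=e^{2\pi x}$ and $q^y=q(\cdot+y)$. The letter $\sigma$ denotes a sign.

**Spaces.** The domain $\mathcal D$ of $L_0$ consists of those $u\in H^1$ that extend to the Hardy space of the strip $0<\operatorname{Im}x<1$. It is preserved by multipliers that are bounded and holomorphic in $|\operatorname{Im}x|<5/4$. We have
$$L_qu=-iu'+u(\cdot+i)-(1+q)u .$$
We use the same formula on the Hilbert space $\mathcal X=\cosh^8(x)\,\mathcal D$. This space contains $Y^{\pm1}\mathcal D$, and it contains $e_\zeta$ for $|\operatorname{Im}\zeta|\le2\pi$. Put $\mathcal T=\cosh^{-8}(x)L^2$. We measure local size by
$$|u|_y=\|u\|_{H^1(y,y+1)}+\sup_{0\le s\le1}\|u(\cdot+is)\|_{L^2(y,y+1)}\le C\|u^y\|_{\mathcal X}.$$

**Resolvents.** For $q\in L^2$, the operator $q(L_0+1)^{-1}$ is Hilbert–Schmidt. So $L_q$ is self-adjoint on $\mathcal D$, with essential spectrum $[0,\infty)$. Let $R_q(z)=(L_q-z)^{-1}$. From $\|qu\|_2\le\|q\|_2\|u\|_\infty$ we get, for $q$ and $z$ in bounded sets,
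$$
\|R_q(z)\|_{L^2\to\mathcal D}+\|R_q(z)q\|_{\rm HS}\le C/\operatorname{dist}(z,\operatorname{spec}L_q). \tag{2.1}
$$
If $q_n\rightharpoonup\phi$ in $L^2$, then $L_{q_n}\to L_\phi$ in the strong resolvent sense. Indeed, for nonreal $z$ the sequence $R_{q_n}(z)g$ is bounded in $\mathcal D$, and local compactness identifies its weak limit as $R_\phi(z)g$. For self-adjoint operators, weak resolvent convergence implies strong resolvent convergence.

**Determinants.** Let $\Delta_q(z)=\det_2(1-R_0(z)q)$ for $z\notin[0,\infty)$. It is holomorphic in $z$, smooth in $q$ and translation invariant. Its zeros are the eigenvalues of $L_q$, with multiplicity. We have $\log|\det_2(1+T)|\le\frac12\|T\|^2_{\rm HS}$ and $(1-R_0q)^{-1}=1+R_qq$. The product rule for $\det_2$ therefore gives, on bounded sets,
$$
\big|\log|\Delta_q(z)|\big|\le C|\operatorname{Im}z|^{-2}. \tag{2.2}
$$

**Results quoted from [KVW].** The function $f$ maps the strip $\Omega^\sigma=\{0<\sigma\operatorname{Im}\zeta<2\pi\}$ conformally onto the plane slit along $[0,\infty)$ and $[0,\infty)+2\pi i\sigma$. Let $\zeta=\zeta_\sigma(z)$ be its inverse. Call $(\sigma,z)$ *regular* if $z$ and $z-2\pi i\sigma$ are both nonreal. Define
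$$
A^\sigma_q(z)=Y^{-\sigma}R_q(z-2\pi i\sigma)Y^\sigma,\qquad K^\sigma_q=R_q-A_q^\sigma,
$$
$$
\tau^\sigma_q(z)=\frac{\Delta_q(z-2\pi i\sigma)}{\Delta_q(z)},\qquad \gamma=\frac{i\sigma}{f'(\zeta)}.
$$
Since $Y(x+i)=Y(x)$, we have $L_qY^\sigma=Y^\sigma(L_q-2\pi i\sigma)$. Thus $A_q^\sigma(z):\mathcal T\to\mathcal X$ is a right inverse of $L_q-z$, and it is a left inverse on $Y^{-\sigma}\mathcal D$.

For $q\in C_c^\infty$, put $\varphi_q^\sigma(z)=(1+R_q(z)q)e_\zeta$. At regular points, [KVW, §§2–3] proves
$$
K^\sigma_0(z)=\gamma|e_\zeta\rangle\langle e_{\bar\zeta}|,\qquad 1+\gamma\langle e_{\bar\zeta},q\varphi^\sigma_q\rangle=\tau^\sigma_q\,e^{\gamma\int q}. \tag{2.3}
$$
By continuity, this also holds for compactly supported $q\in L^2$.

**Results quoted about the flow.**

* Data in $H^\infty$ give global smooth solutions. Their $L^2$ norm is conserved, and their $H^1$ norm is bounded in terms of $\|q_0\|_{H^1}$ [ABFS].
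* The solution map extends continuously from $L^2$ to $C([-T,T];L^2)$ [IS, CLOP].
* For smooth solutions, $\Delta_{q(t)}(-\kappa)$ is conserved when $\kappa$ is large. Moreover, the orbits of a bounded, $L^2$-equicontinuous set of smooth data form an $L^2$-equicontinuous set [HKV, Proposition 4.1 and Theorem 1.1].

By analyticity and approximation, every $L^2$ solution satisfies $\Delta_{q(t)}=\Delta_{q_0}$. Also, the set $\mathcal O=\{q(t)^y:t,y\in\mathbb R\}$ is precompact in $L^2_{\rm loc}$.

## 3. Jost solutions for $L^2$ potentials

Split $q=a+b$, with $a=q1_{\sigma x<0}$ and $b=q1_{\sigma x>0}$. Define
$$
\Psi^\sigma_q(z)=\tau_a^\sigma(z)\,\big(1+R_q(z)b\big)\big(1+A_a^\sigma(z)a\big)e_\zeta. \tag{3.1}
$$
This makes sense for every $q\in L^2$. Indeed, $Y^\sigma e_\zeta$ is bounded on $\sigma x<0$, and every function in $e_\zeta+Y^{-\sigma}\mathcal D$ is bounded on $\sigma x>0$.

At regular points, $\Psi^\sigma_q(z)\in\mathcal X$ is holomorphic in $z$ and smooth in $q$. It is bounded for bounded $q$, locally uniformly in $z$. By (2.1) and (2.2), for $q$ and $z$ in bounded sets,
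$$
\|\Psi_q^\sigma(z)\|_{\mathcal X}\le\exp\big(C|\operatorname{Im}z|^{-2}\big),\qquad 0<|\operatorname{Im}z|\le1. \tag{3.2}
$$

**Lemma 2.** *Let $(\sigma,z)$ be regular. If $e^{|\operatorname{Im}\zeta||x|}q\in L^2$, then*
$$
\varphi^\sigma_q=\exp\Big(\frac{i}{f'(\zeta)}\int_{-\sigma\infty}^0q\Big)\Psi_q^\sigma. \tag{3.3}
$$
*For every $q\in L^2$,*
$$
K_q^\sigma(z)=\frac{\gamma}{\tau_q^\sigma(z)}\,|\Psi_q^\sigma(z)\rangle\langle\Psi_q^{-\sigma}(\bar z)|, \tag{3.4}
$$
$$
(\Psi^\sigma_q)^y=\exp\Big(i\zeta y+\frac i{f'(\zeta)}\int_0^yq\Big)\Psi^\sigma_{q^y}. \tag{3.5}
$$
*Moreover $\Psi_q^\sigma\neq0$, $(L_q-z)\Psi_q^\sigma=0$, and*
$$
|\Psi_q^\sigma|_y\le C\exp\big(-y\operatorname{Im}\zeta+C|y|^{1/2}\big). \tag{3.6}
$$

*Proof.* First let $q$ have compact support. The resolvent identity and (2.3) give
$$K_q=(1+A_qq)K_0(1+qR_q)=\gamma\,|(1+A_qq)e_\zeta\rangle\langle\varphi_q^{-\sigma}(\bar z)|.$$
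Since $\langle\varphi_q^{-\sigma}(\bar z),qe_\zeta\rangle=\langle e_{\bar\zeta},q\varphi^\sigma_q(z)\rangle$, it follows that
$$\varphi_q=(1+A_qq)e_\zeta+K_qqe_\zeta=\tau_qe^{\gamma\int q}(1+A_qq)e_\zeta .$$
Apply this to $a$, and use $\varphi_q=(1+R_qb)\varphi_a$. This gives (3.3).

The two displays, together with (3.3) at $(\sigma,z)$ and at $(-\sigma,\bar z)$, give (3.4). The identity $(\varphi_q)^y=e^{i\zeta y}\varphi_{q^y}$ gives (3.5). All three identities extend by continuity. The bound (3.6) follows from (3.5) and Cauchy–Schwarz.

If $K_q=0$, then $K_{q^y}=0$ for all $y$. Since $q^y\rightharpoonup0$ as $y\to\infty$, this would give $K_0=0$, which is false. So $\Psi_q^\sigma$ is nonzero and spans the range of $K_q$. That range is annihilated by $L_q-z$. ∎

The next lemma lets us treat the nonlocal eigenvalue equation like a second-order ODE. Let $\rho(x)=\pi^{-1/2}\int_{-\infty}^xe^{-s^2}ds$. The commutator $[L_0,\rho]$ is bounded from $\mathcal X$ to $\mathcal T$. For $|\operatorname{Im}z|<2\pi$, *including real $z$*, put
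$$E_q(z)=A_q^-(z)-A_q^+(z),\qquad \Pi_q(z)=E_q(z)[L_0,\rho].$$
The operator $\Pi_q(z)$ on $\mathcal X$ is norm continuous in $(q,z)$.

**Lemma 3.** *The rank of $\Pi_q(z)$ is at most two. For nonreal $z$, the vectors $\Psi^\pm_q(z)$ are linearly independent and fixed by $\Pi_q(z)$. For any compact set of pairs $(q,z)$, there are finitely many $g_l\in C_c^\infty$ such that, on this set,*
$$
\|u\|_{\mathcal X}\le2\|(1-\Pi_q(z))u\|_{\mathcal X}+\sum_l|\langle g_l,u\rangle|\qquad(u\in\mathcal X). \tag{3.7}
$$

*Proof.* For nonreal $z$, the operator $E_q=K_q^+-K_q^-$ has rank at most two. This persists for real $z$ by continuity.

Let $u=\Psi^\sigma_q(z)$ and
$$g=[L_0,\rho]u=(L_q-z)\rho u=-(L_q-z)(1-\rho)u.$$
By (3.6), both $Y^{-1}\rho u$ and $Y(1-\rho)u$ lie in $\mathcal D$. Hence $A^-_qg=\rho u$ and $A_q^+g=-(1-\rho)u$, so $\Pi_qu=u$. If $\Psi^+_q$ and $\Psi_q^-$ were proportional, (3.6) would make them eigenfunctions with a nonreal eigenvalue.

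Finally, a compact family of compact operators satisfies $\|\Pi u\|\le\frac14\|u\|+\sum|\ell_l(u)|$ for some finite set of functionals $\ell_l\in\mathcal X^*$. Since $C_c^\infty$ is dense in $\mathcal X^*$, this gives (3.7). ∎

For $\lambda>0$, let $\alpha(\lambda)>0>\beta(\lambda)$ be the real solutions of $f(\xi)=\lambda$. They extend holomorphically to a neighbourhood of $(0,\infty)$. There $(\zeta_+,\zeta_-)=(\alpha,\beta)$ above the axis, and $(\zeta_+,\zeta_-)=(\beta,\alpha)$ below it.

**Lemma 4.** *Let $g\in C_c^\infty$ and let $I\subset(0,\infty)$ be compact. Then, uniformly for $q$ in bounded subsets of $L^2$,*
$$
\sup_{0<|\eta|\le1}\int_I|\langle g,\Psi_q^\sigma(\lambda+i\eta)\rangle|^2\,d\lambda\le C. \tag{3.8}
$$

*Proof.* By Fatou's lemma we may assume $q\in C_c^\infty$. Put
$$\tilde g_z=g+qR_q(z)g=(1-qR_0(z))^{-1}g,$$
so that $R_q(z)g=R_0(z)\tilde g_z$. The functions $\tilde g_z$ are supported in a fixed bounded interval. On $L^2$ of that interval, $qR_0(z)$ continues holomorphically across $(0,\infty)$ from either side, as a compact operator. To see this, indent the Fourier contour at the two simple real roots. By the analytic Fredholm theorem, $\tilde g_z$ continues meromorphically.

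Away from the poles, Plancherel's theorem gives
$$\lim_{\eta\downarrow0}\eta\|R_q(\lambda\pm i\eta)g\|_2^2=\frac12\sum_{\xi=\alpha(\lambda),\,\beta(\lambda)}\frac{|\langle\tilde g_{\lambda\pm i0},e_\xi\rangle|^2}{|f'(\xi)|}.$$
By the spectral theorem, $\int_{\mathbb R}\eta\|R_q(\lambda\pm i\eta)g\|_2^2\,d\lambda=\pi\|g\|_2^2$.

Let $F(z)=\langle g,\Psi_q^\sigma(z)\rangle$. We have $\langle g,\varphi^\sigma_q(z)\rangle=\langle\tilde g_{\bar z},e_\zeta\rangle$, and the factor in (3.3) is unimodular for real $\zeta$. Fatou's lemma therefore gives $\|F(\cdot\pm i0)\|_{L^2(I')}\le C_{I'}\|g\|_2$ for each compact $I'\subset(0,\infty)$. In particular, the continuations of $F$ have no poles on $(0,\infty)$.

It remains to move off the axis. We may assume that $I$ lies in the interior of $I'=[\lambda',\lambda'']$, with $\lambda''-\lambda'\le1$. Take the triangle, above or below the axis, with base $I'$ and base angles $\pi/8$. Put
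$$G(z)=\exp\big(-(z-\lambda')^{-3}-(\lambda''-z)^{-3}\big).$$
Then $|G|\le1$ on the triangle. By (3.2), $GF$ is uniformly bounded on the two slanted sides.

Apply Cauchy's formula to $GF$. The contribution of the base is uniformly bounded in $L^2$ on horizontal lines. The contribution of the slanted sides is uniformly bounded near $I$. Since $|G|$ is bounded below near $I$, this proves (3.8) for small $|\eta|$. For the remaining $\eta$, use (3.2). ∎

We say that a holomorphic function on one side of an interval is of *Hardy class* if its $L^2$ norms over compact subintervals stay bounded as in (3.8). We use two standard facts.

* **(H1)** A Hilbert-space-valued function of Hardy class has boundary values, in norm, almost everywhere. They are nonzero almost everywhere unless the function vanishes identically. The same holds for sums of products of two scalar functions of Hardy class.
* **(H2)** If scalar functions satisfy uniform Hardy bounds and converge pointwise, then their boundary values converge weakly in $L^2_{\rm loc}$ to those of the limit.

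By (3.7) and (3.8), $\Psi_q^\sigma$ is of Hardy class with values in $\mathcal X$. Its boundary values are fixed by $\Pi_q(\lambda)$. On each side of the axis, choose $g_1,g_2$ so that the $2\times2$ determinant $\det\langle g_l,\Psi^\sigma_q\rangle$ is not identically zero, and apply (H1). We obtain, for almost every $\lambda>0$:
$$
\{\Psi_q^\pm(\lambda+i0)\}\ \text{ and }\ \{\Psi_q^\pm(\lambda-i0)\}\ \text{ are both bases of }\operatorname{Ran}\Pi_q(\lambda). \tag{3.9}
$$

## 4. Time evolution

Let $M=D\coth(D/2)$ and $\Phi(q)=Mq-2q-q^2$, so that (ILW) reads $q_t=\Phi(q)_x$. For a smooth solution, define $H$ by $H_x=q$, $H_t=\Phi(q)$ and $H(0,0)=0$. For real $\chi\in C_c^\infty$ with $\int\chi=1$,
$$H(t,x)=\int\chi(y)\Big(\int_y^xq(t)+\int_0^yq_0\Big)dy+\int_0^t\langle\chi,\Phi(q(s))\rangle\,ds .$$
This formula extends $H$ continuously to $L^2$ solutions, independently of $\chi$. Dilating $\chi$ to width $1+|t|$ makes the last term bounded. Hence
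$$
|H(t,x)|\le C(1+|t|+|x|)^{1/2}. \tag{4.1}
$$
Define
$$p(\zeta)=2\zeta f(\zeta)-\zeta^2,\qquad\Theta(t,y;\zeta)=\zeta y+p(\zeta)t+\frac{H(t,y)}{f'(\zeta)},$$
and $u^\sigma(t;z)=e^{i\Theta(t,0;\zeta)}\Psi^\sigma_{q(t)}(z)$. By (3.5),
$$
u^\sigma(t;z)^y=e^{i\Theta(t,y;\zeta)}\,\Psi^\sigma_{q(t)^y}(z). \tag{4.2}
$$
The time part of the ILW linear system (compare [KAS]) is
$$B_q(z)=i\partial_x^2+2z\partial_x+V,\qquad V=q'+iMq.$$
For $q\in L^2$ we have $V\in H^{-1}$. So, for $g\in C_c^\infty$, the expression $\langle g,B_q(z)u\rangle$ is continuous in $(q,z,u)$, and
$$
|\langle g,B_q(z)u\rangle|\le C_g(1+|z|+\|q\|_2)\|u\|_{\mathcal X}. \tag{4.3}
$$

**Lemma 5.** *For every $L^2$ solution, every regular $(\sigma,z)$ and every $g\in C_c^\infty$,*
$$\partial_t\langle g,u^\sigma\rangle=\langle g,B_{q(t)}(z)u^\sigma\rangle.$$

*Proof.* First fix a potential $q\in C_c^\infty$. Put $X=\Phi(q)'$ and $\varphi=\varphi_q^\sigma(z)$. We have $\hat V=2i\xi(1-e^{-\xi})^{-1}\hat q$, and this multiplier is holomorphic for $|\operatorname{Im}\xi|<2\pi$. Hence $V$, $Ve_\zeta$ and all their derivatives lie in $\mathcal D$, and $V(\cdot+i)=V-2q'$. Similarly, $e^{\kappa|x|}X\in L^2$ for all $\kappa<2\pi$.

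All derivatives of $\varphi-e_\zeta=R_0q\varphi$ lie in $\mathcal D$, and $B_0e_\zeta=ip(\zeta)e_\zeta$. Thus $(B_q-ip)\varphi\in\mathcal D$. Using $\varphi(\cdot+i)=(z+1+q)\varphi+i\varphi'$, we compute
$$
(L_q-z)(B_q-ip)\varphi=(iq''+2zq'-iV')\varphi+2iq'\varphi'-2q'\varphi(\cdot+i)=X\varphi .
$$
Therefore $(B_q-ip)\varphi=R_qX\varphi=\partial_s\varphi_{q+sX}|_{s=0}$. By (3.3),
$$\partial_s\Psi_{q+sX}\big|_{s=0}=\Big(B_q-ip-\frac{i\,\Phi(q)(0)}{f'(\zeta)}\Big)\Psi_q .$$
When tested against $g$, both sides are continuous in $q\in H^2$. So the identity holds for all $q\in H^2$, and the chain rule proves the lemma for smooth solutions. Its time-integrated form passes to $L^2$ limits. ∎

**Lemma 6.** *Fix $\lambda>0$ at which the four boundary values $\Psi_{q_0}^\sigma(\lambda\pm i0)$ exist. Let $v_\eta(t)$ be a linear combination, with constant coefficients, of the four functions $u^\sigma(t;\lambda\pm i\eta)$. If $v_\eta(0)\to0$ in $\mathcal X$ as $\eta\downarrow0$, then $v_\eta(t)\to0$ for every $t\geq0$.*

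*Proof.* Use (3.7) on the compact set $q([0,T])\times(\lambda+i[-1,1])$. Together with Lemma 5, (4.3) and Gronwall's inequality, it shows that the four functions are bounded on $[0,T]$, uniformly in $\eta$.

Consequently $(1-\Pi_{q(t)}(\lambda))v_\eta=o(1)$ and $\partial_t\langle g_l,v_\eta\rangle=\langle g_l,B_{q(t)}(\lambda)v_\eta\rangle+o(1)$, uniformly on $[0,T]$. A second use of (3.7) gives
$$\|v_\eta(t)\|_{\mathcal X}\le o(1)+C\int_0^t\|v_\eta(s)\|_{\mathcal X}\,ds.$$
Gronwall's inequality finishes the proof. ∎

## 5. Weak limits are reflectionless

For nonreal $z$ near $(0,\infty)$, write $\Psi^\alpha$ and $\Psi^\beta$ for the Jost solutions with wave numbers $\alpha(z)$ and $\beta(z)$. Thus $\Psi^\beta=\Psi^-$ above the axis and $\Psi^\beta=\Psi^+$ below it.

Call $\phi\in L^2$ *reflectionless* if $\Psi^\beta_\phi(\lambda+i0)$ and $\Psi^\beta_\phi(\lambda-i0)$ are linearly dependent for almost every $\lambda>0$.

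**Proposition 7.** *If $t_n\to\infty$ and $q_n=q(t_n)^{y_n}\rightharpoonup\phi$, then $\phi$ is reflectionless.*

*Proof.* By Montel's theorem, along a subsequence $\Psi^\sigma_{q_n}(z)\rightharpoonup U^\sigma(z)$ in $\mathcal X$ for $0<|\operatorname{Im}z|<2\pi$, with $U^\sigma$ holomorphic. Since $\tau_{q_n}=\tau_{q_0}$, the limit of (3.4) is
$$K_\phi^\sigma(z)=\frac{\gamma}{\tau^\sigma_{q_0}(z)}\,|U^\sigma(z)\rangle\langle U^{-\sigma}(\bar z)|.$$
So $U^\sigma(z)$ is a nonzero multiple of $\Psi^\sigma_\phi(z)$. It inherits (3.8), and by (3.7) it is of Hardy class in $\mathcal X$. By (H1), it suffices to show that $U^\beta(\lambda\pm i0)$ are dependent almost everywhere.

Put $\Xi_n(z)=\Theta(t_n,y_n;\alpha(z))-\Theta(t_n,y_n;\beta(z))$. This function is holomorphic near $(0,\infty)$ and real on it.

Let $d=\alpha-\beta$. The equation $f(\alpha)=f(\beta)$ gives $e^{-\beta}-e^{-\alpha}=d$, and hence
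$$p(\alpha)-p(\beta)=d\,(e^{-\alpha}+e^{-\beta}-2)=\Lambda(d).$$
Let $s_n=t_n+|y_n|$. We may assume $(t_n,y_n)/s_n\to(t_*,y_*)\ne(0,0)$. By (4.1),
$$\Xi_n/s_n\to\Xi:=y_*d+t_*\Lambda(d)$$
locally uniformly. The function $\Xi$ is nonconstant, so $\Xi'$ vanishes only on a discrete set.

Fix $\lambda_0>0$ outside that set, and let $\varepsilon=\operatorname{sgn}\Xi'(\lambda_0)$. On a small disc about $\lambda_0$ we have $\varepsilon\operatorname{Re}\Xi_n'\ge cs_n$ for large $n$, with $c>0$. On the half-disc $\varepsilon\operatorname{Im}z>0$, therefore, $|e^{i\Xi_n}|\le1$ and $e^{i\Xi_n}\to0$ pointwise.

By (3.9), there are measurable functions $\nu_1,\nu_2$, finite almost everywhere, such that
$$\Psi^\beta_{q_0}(\lambda-\varepsilon i0)=\nu_1\Psi^\beta_{q_0}(\lambda+\varepsilon i0)+\nu_2\Psi^\alpha_{q_0}(\lambda+\varepsilon i0).$$
Lemma 6 and (4.2) give, with the *same* coefficients,
$$\Psi^\beta_{q_n}(\lambda-\varepsilon i0)=\nu_1\Psi^\beta_{q_n}(\lambda+\varepsilon i0)+\nu_2\,e^{i\Xi_n(\lambda)}\Psi^\alpha_{q_n}(\lambda+\varepsilon i0).$$
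Pair this with $g\in C_c^\infty$. By Lemma 4 and (H2), the boundary values of $e^{i\Xi_n}\langle g,\Psi^\alpha_{q_n}\rangle$ tend weakly to zero near $\lambda_0$. Those of $\langle g,\Psi_{q_n}^\beta\rangle$ tend weakly to those of $\langle g,U^\beta\rangle$.

Take weak limits on the sets where $|\nu_1|+|\nu_2|\le m$, for $m\in\mathbb N$ and a countable dense family of $g$. We obtain $U^\beta(\lambda-\varepsilon i0)=\nu_1U^\beta(\lambda+\varepsilon i0)$ almost everywhere near $\lambda_0$. ∎

## 6. Rigidity

**Proposition 8.** *Let $\phi\in L^2$ be reflectionless, and suppose that $L_\phi$ has at most one negative eigenvalue. Then $\phi=0$, or $\phi$ is a translate of some $Q_\theta$.*

*Proof.* We omit the subscript $\phi$.

**Step 1: a Wronskian.** Let $\omega=\frac12(1+\tanh\pi x)$ and $\mathcal H=L^2(\omega'dx)$. Put
$$W(v,u)=\langle v,u\rangle_{\mathcal H}-\overline{v(i/2)}\,u(i/2).$$
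Let $\tilde\omega$ be $\omega$ or $\omega-1$. If $u,v\in\mathcal X$ and $|\tilde\omega(y)|\,|u|_y|v|_y$ decays exponentially at both ends, then
$$
\int\tilde\omega\,(\bar v\,Lu-\overline{Lv}\,u)=iW(v,u). \tag{6.1}
$$
Indeed, the derivative term gives $i\int\omega'\bar vu$. The shift term is $\int\tilde\omega\,(F(x+i)-F(x))\,dx$, where $F(x)=u(x)\overline{v(\bar x+i)}$ is holomorphic in the strip. The function $\tilde\omega$ is $i$-periodic, and its only pole in the strip is at $i/2$, with residue $1/2\pi$. So the shift term equals $-iF(i/2)$. (Such commutators with $\tanh$ occur in the work of Howland and Kato on positive commutators.)

**Step 2: continuation across the spectrum.** Work in a small disc about a point $\lambda_0>0$, on which $|\operatorname{Im}\beta|<\pi$. Apply (6.1) to $u=v=\Psi^\beta(z)$. Take $\tilde\omega=\omega$ if $\operatorname{Im}z<0$, and $\tilde\omega=\omega-1$ if $\operatorname{Im}z>0$. The decay condition holds by (3.6). In both cases,
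$$W(u,u)=2\operatorname{Im}z\int\tilde\omega|u|^2<0 .$$
Hence $S(z)=u/u(i/2)$ is holomorphic off the axis, with $\|S(z)\|_{\mathcal H}<1$.

Since $\phi$ is reflectionless, the two boundary values of $S$ agree almost everywhere. By Morera's theorem, $S$ is holomorphic in the whole disc. By the maximum principle, $\|S\|_{\mathcal H}<1$ throughout the disc.

Let $\operatorname{Im}z<0$, $v=S(\bar z)$ and $g\in C_c^\infty$. By (6.1) and (3.6),
$$iW(v,R(z)g)=\int(\omega-1)\bar vg,\qquad iW(v,A^+(z)g)=\int\omega\,\bar vg .$$
So $W(v,K^+(z)g)=i\langle v,g\rangle$. This determines the scalar factor in (3.4), and shows that $K^+(z)$ equals
$$\mathcal N(z):=\frac{i\,|S(z)\rangle\langle S(\bar z)|}{\langle S(\bar z),S(z)\rangle_{\mathcal H}-1}.$$
Taking adjoints gives $-K^-(z)=\mathcal N(z)$ for $\operatorname{Im}z>0$.

In the rest of the proof, holomorphy and norms of operators refer to their compressions to $L^2$ of an arbitrary bounded interval. The denominator of $\mathcal N$ does not vanish, so $\mathcal N$ is holomorphic in the disc.

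We have shown that $\sigma K^\sigma=\mathcal N$ on the branch $\zeta=\beta(z)$, on both sides of the axis. Since $E=K^+-K^-$, on the branch $\zeta=\alpha(z)$ we have $\sigma K^\sigma=E-\mathcal N$. This is also holomorphic. Therefore
$$k(\zeta)=\sigma\,e_{-\zeta}\,K^\sigma(f(\zeta))\,e_\zeta\qquad(\zeta\in\Omega^\sigma)$$
is holomorphic across $\mathbb R\setminus\{0\}$.

**Step 3: rationality.** The definitions give $K^-(z-2\pi i)=-YK^+(z)Y^{-1}$. Hence $k(\zeta-2\pi i)=k(\zeta)$, and $k$ is a meromorphic function of $w=e^{-\zeta}\in\mathbb C\setminus\{0,1\}$. It has at most two poles there. They are simple and come from the negative eigenvalue. Moreover,
$$\|k(\zeta)\|\le C\sum_{l=-1}^1|\operatorname{Im}f(\zeta)-2\pi l|^{-1}\qquad(|\operatorname{Im}\zeta|<2\pi).$$

Suppose that $k$ is holomorphic and $f$ is univalent on a disc in this strip, with centre $\zeta_0$ and radius $r$. By Koebe's theorem, the image of the disc contains a disc of radius $r|f'(\zeta_0)|/4$ about $f(\zeta_0)$. Averaging the subharmonic function $\|k\|^{1/2}$ over the latter disc gives
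$$\|k(\zeta_0)\|\le \frac{C}{r|f'(\zeta_0)|}.$$
Take $r=1$ when $|\operatorname{Im}\zeta_0|\le\pi$ and $|\operatorname{Re}\zeta_0|$ is large. Take $r=|\zeta_0|/2$ when $\zeta_0$ is small. In each case $\operatorname{Re}(f'/f'(\zeta_0))>0$ on the disc, so $f$ is univalent there.

We find that $k=O(1)$ at $w=0$, that $k=O(|w-1|^{-2})$ at $w=1$, and that $k=O(|w|^{-1})$ at infinity. Clearing denominators therefore turns $k$ into an operator polynomial $P(w)$ of degree at most $3$.

**Step 4: degree one.** At regular points, $P(w)$ has rank one. Its range is spanned by $e_{-\zeta}\Psi^\sigma$, which grows subexponentially by (3.6). By interpolation, the coefficients of $P$ have their ranges in a finite-dimensional space of such functions.

Choose $g$ with $P(w)g\not\equiv0$, and divide $P(w)g$ by the greatest common divisor of its components. We obtain a vector polynomial $m(w)$ without zeros, which spans the range of $P(w)$ at regular points. Since $k(\bar\zeta)=-k(\zeta)^*$,
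$$P(w)=s(w)\,|m(w)\rangle\langle m(\bar w)|$$
for a rational function $s$. This function has no finite poles, because $m$ has no zeros. Hence $2\deg m\le3$, so $\deg m\le1$. The eigenvalue equation becomes
$$
-im'-\phi m+w\,\big(m(\cdot+i)-m\big)=0. \tag{6.2}
$$

Consider a function holomorphic in the strip, whose local $L^2$ norms grow subexponentially and whose two boundary values agree. It extends to an $i$-periodic entire function, and its Laurent series in $e^{2\pi x}$ shows that it is constant. By (6.2), this applies to the leading coefficient of $m$, which we normalize to be $1$.

If $\deg m=0$, then (6.2) gives $\phi=0$. Assume $\phi\ne0$. Then $m=w+\mu(x)$, where
$$
\phi=\mu(\cdot+i)-\mu,\qquad \mu'=i\phi\mu . \tag{6.3}
$$

**Step 5: integration.** On $\mathbb R$, (6.3) gives $\mu=-\varrho e^{i\vartheta}$, with $\varrho>0$ constant and $\vartheta'=\phi$. Both boundary values of $\mu(x)+\overline{\mu(\bar x+i)}$ equal $\phi+2\operatorname{Re}\mu$, so this function is constant. Thus
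$$\vartheta'=2\varrho\cos\vartheta+\text{const}.$$
Since $0\neq\vartheta'\in L^2$, the function $\vartheta$ runs between two consecutive zeros of the right side. So $\vartheta(\pm\infty)=\vartheta_0\pm\theta$, with $\vartheta_0\in\pi\mathbb Z$ and $0<|\theta|\le\pi$.

By the Phragmén–Lindelöf principle, $\mu$ is bounded in the strip. Its boundary values have the same limits on both edges, so $\mu\to\mu(\pm\infty)$ uniformly across the strip. Cauchy's theorem and (6.3) give
$$2\theta=\int\phi=i\big(\mu(+\infty)-\mu(-\infty)\big)=2\varrho\, e^{i\vartheta_0}\sin\theta .$$
Hence $e^{i\vartheta_0}=1$, $|\theta|<\pi$ and $\varrho=\theta/\sin\theta$. We may take $\vartheta_0=0$. Then $\vartheta'=2\varrho(\cos\vartheta-\cos\theta)>0$, so $\theta>0$. The solutions of this equation are
$$\tan(\vartheta/2)=\tan(\theta/2)\tanh\big(\theta(x-x_0)\big).$$
Differentiating gives $\phi=Q_\theta(\cdot-x_0)$. ∎

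## 7. Proof of Theorem 1(a) and (b)

Write $\lambda_j=\lambda(\theta_j)$. Near $\lambda_j$, the operator $A_q^+$ is holomorphic. So the residue of $K_q^+$ at $\lambda_j$ is minus the eigenprojection. Since $K_q^+$ has rank one, the eigenvalue is simple. Let $\psi_j(t)$ be a corresponding normalized eigenfunction of $L_{q(t)}$.

**Lemma 9.** *For all $t$ and $y$,*
$$\|\psi_j(t)^y\|_{\mathcal X}\le C_j\exp\Big(-\theta_j|y-c_jt|+C_j(1+|t|+|y|)^{1/2}\Big).$$

*Proof.* By (3.1), $\Psi_q^\sigma$ is meromorphic near $(-\infty,0)$. If $q$ has compact support, (3.3) shows that $\Delta_q\Psi_q^\sigma$ is holomorphic there. The same follows for all $q\in L^2$, by approximating on small circles that avoid the zeros of $\Delta_q\Delta_a$. Thus, for $q\in\mathcal O$, the function $(z-\lambda_j)\Psi_q^\sigma(z)$ is holomorphic on a fixed small disc $|z-\lambda_j|\le2r$.

These functions are bounded on $|z-\lambda_j|\le r$, uniformly for $q\in\mathcal O$. To see this, take any sequence $q_n\in\mathcal O$, with halves $a_n$ as in (3.1). By Montel's theorem and (2.2), a subsequence of $\Delta_{a_n}$ converges to a function that is not identically zero. Choose a circle about $\lambda_j$, of radius between $r$ and $2r$, that avoids its zeros. On this circle, (3.1) is uniformly bounded for large $n$. Now apply the maximum principle.

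Let $\Gamma^\sigma_q$ be the residue of $\Psi^\sigma_q$ at $\lambda_j$. By (3.4),
$$
|\psi_j(t)^y\rangle\langle\psi_j(t)^y|=C'\,|\Gamma^+_{q(t)^y}\rangle\langle\Gamma^-_{q(t)^y}|, \tag{7.1}
$$
where $C'\ne0$ depends only on $j$ and $\Delta_{q_0}$. So the residues of $u^+(t)$ and $u^-(t)$ are nonzero and proportional. By Lemma 5 and the uniform bound, both solve $\partial_tu=B_{q(t)}(\lambda_j)u$. Their ratio is therefore constant in time.

Put $\zeta_j=\zeta_+(\lambda_j)=\log(\sin\theta_j/\theta_j)+i\theta_j$, so that $\zeta_-(\lambda_j)=\bar\zeta_j$. By (4.2),
$$\|\Gamma^-_{q(t)^y}\|_{\mathcal X}=C''e^{-2\operatorname{Im}\Theta(t,y;\zeta_j)}\|\Gamma^+_{q(t)^y}\|_{\mathcal X}$$
with a constant $C''>0$. Both norms are bounded. So (7.1) gives $\|\psi_j(t)^y\|_{\mathcal X}\le Ce^{-|\operatorname{Im}\Theta(t,y;\zeta_j)|}$.

Finally, $p=f^2-(1-e^{-\zeta})^2$ gives $\operatorname{Im}p(\zeta_j)=-\theta_jc_j$. The lemma now follows from (4.1). ∎

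Define $x_j(t)$ to be a median of the probability density $|\psi_j(t)|^2$.

**Identification of weak limits.** Suppose that $t_n\to\infty$ and $q(t_n)^{y_n}\rightharpoonup\phi$. By strong resolvent convergence, the negative spectrum of $L_\phi$ is contained in $\{\lambda_j\}$. Also, the eigenprojections at each $\lambda_j$ converge strongly.

If $\lambda_j$ is an eigenvalue of $L_\phi$, it follows that $\psi_j(t_n)^{y_n}$ converges in $L^2$, up to phases, to an eigenfunction of $L_\phi$. Lemma 9 then forces $y_n=c_jt_n+O(t_n^{1/2})$. The speeds $c_j$ are distinct, so this happens for at most one $j$.

By Propositions 7 and 8, $\phi$ is zero or a soliton. By (1.1), such a soliton is a translate of some $Q_j$. The eigenfunction in (1.1) has even, strictly positive modulus, so the medians converge. We conclude that
$$
\phi=0,\quad\text{or else}\quad\phi=Q_j(\cdot-x_0)\ \text{ and }\ x_j(t_n)-y_n\to x_0\ \text{ for some }j. \tag{7.2}
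$$

**Every soliton occurs.** The functions $\psi_j(t)$ are bounded in $\mathcal D$, and
$$|\lambda_j|\le\int q|\psi_j|^2\le\|q_0\|_2\|\psi_j(t)\|_\infty.$$
Given $t_n\to\infty$, choose $y_n$ to maximize $|\psi_j(t_n)|$. Along a subsequence, $q(t_n)^{y_n}\rightharpoonup\phi$ and $\psi_j(t_n)^{y_n}\rightharpoonup\psi\ne0$, with $L_\phi\psi=\lambda_j\psi$. So the second case of (7.2) holds with this $j$. Since the sequence $t_n$ was arbitrary,
$$
q(t)^{x_j(t)}\to Q_j\ \text{ weakly and in }L^2_{\rm loc},\qquad x_j(t)=c_jt+O_j(t^{1/2}). \tag{7.3}
$$

**Conclusion.** Take any $t_n\to\infty$ and $y_n\in\mathbb R$. Pass to a subsequence along which $q(t_n)^{y_n}\to\phi$ in $L^2_{\rm loc}$, and each $y_n-x_j(t_n)$ with $j\le J$ converges in $[-\infty,\infty]$.

If one of these limits is finite, then $r_J(t_n)^{y_n}\to0$ in $L^2_{\rm loc}$, by (7.3). Otherwise $r_J(t_n)^{y_n}\to\phi$. By (7.2), $\phi$ is then zero or a translate of $Q_l$ with $l>J$. Since $\|Q_\theta\|_\infty=2\theta\tan(\theta/2)$ increases with $\theta$, this proves (a).

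If $q_0\in H^1$, the orbit is bounded in $H^1$, and the same convergence is locally uniform. This proves (b). ∎

## 8. Proof of Theorem 1(c)

We use that $\Lambda'\ge0$, that $1+\Lambda'\simeq1+|\xi|$, and that $\Lambda''$ is bounded. Summing the Sobolev inequality over unit intervals gives
$$
\int|r||u|^2\le C\|r\|_{\rm ul}\|u\|_{H^{1/4}}^2\le C\|r\|_{\rm ul}\|u\|_2\|u\|_{H^{1/2}}. \tag{8.1}
$$

**A monotonicity formula.** Let $\chi\in C_c^\infty((0,\infty))$ be real, and put $G(s)=\int_{-\infty}^s\chi^2$. For $R\ge1$, put
$$\ell=t+R,\qquad \chi_\ell=\chi(x/\ell),\qquad I(t)=\int G(x/\ell)\,q^2\,dx.$$
The Fourier kernel of $[G(x/\ell),i\Lambda(D)]$ is that of multiplication by $-\ell^{-1}\chi_\ell^2$, times
$$\frac{\Lambda(\xi)-\Lambda(\eta)}{\xi-\eta}=\Lambda'(\eta)+O(|\xi-\eta|).$$
Also $\|[\chi_\ell,\Lambda'(D)]\|=O(\ell^{-1})$. So the commutator equals $-\ell^{-1}\chi_\ell\Lambda'(D)\chi_\ell+O(\ell^{-2})$ in operator norm. For smooth solutions this gives $I'=-\ell^{-1}\mathcal B_\ell(q)+O(\ell^{-2})$, where
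$$\mathcal B_\ell(q)=\|\Lambda'(D)^{1/2}(\chi_\ell q)\|_2^2+\int\Big(\frac x\ell-\frac43q\Big)(\chi_\ell q)^2 .$$
Set $\mathcal B_\ell(q)=+\infty$ if $\chi_\ell q\notin H^{1/2}$. By (8.1), $\mathcal B_\ell$ is bounded below and lower semicontinuous on bounded subsets of $L^2$. By Fatou's lemma, every $L^2$ solution satisfies
$$
I(t_2)+\int_{t_1}^{t_2}\mathcal B_\ell(q(t))\,\frac{dt}\ell\le I(t_1)+\frac C{t_1+R}\qquad(0\le t_1\le t_2). \tag{8.2}
$$

**No mass escapes at infinite speed.** Take $\chi$ supported in $[v_0,v_0+1]$, with $\int\chi^2=1$. Choose $v_0$ larger than all the $c_j$, and so large that (8.1) gives $\mathcal B_\ell\ge0$. Then $I(t)\le\int_{x>v_0R}q_0^2+C/R$. Letting $t\to\infty$ and then $R\to\infty$, we get
$$
\|q(t)\|_{L^2(x>(v_0+2)t)}\to0. \tag{8.3}
$$

**The mass distribution converges.** From now on take $R=1$. If $\operatorname{supp}\chi$ contains no $c_j$, then (a) gives $\|q1_{\operatorname{supp}\chi_\ell}\|_{\rm ul}\to0$. By (8.1), $\mathcal B_\ell\ge0$ for large $t$. So $I(t)$ converges, by (8.2).

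Differences of the corresponding functions $G$ approximate every element of $C_c((0,\infty))$ uniformly. Hence $\|\chi_\ell q\|_2$ converges for *every* $\chi\in C_c^\infty((0,\infty))$. By (7.3), so does $\|\chi_\ell r_J\|_2$.

**The limit is zero.** Fix $\chi$ equal to $1$ on $[v/2,v_0+3]$; we may assume $v_0>v$. If $N<\infty$, take $J=N$. Otherwise take $J$ large. Expand $\mathcal B_\ell(q)$ using $q=\sum_{j\le J}Q_j(\cdot-x_j)+r_J$.

* The terms without $r_J$ converge to $\sum_j\chi(c_j)^2\big(\langle Q_j,\Lambda'(D)Q_j\rangle+c_j\int Q_j^2-\frac43\int Q_j^3\big)$. Each bracket vanishes, as one sees by computing $\frac d{dt}\int xq^2$ for the travelling wave $Q_j$.
* The terms linear in $r_J$ tend to zero by (7.3). So do the terms $\int Q_j(\cdot-x_j)\chi_\ell^2r_J^2$.
* The term cubic in $r_J$ is absorbed by the positive quadratic terms, by (8.1) and (a), once $J$ and $t$ are large.

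Thus $\mathcal B_\ell(q)\ge c\|\chi_\ell r_J\|_2^2-o(1)$ for some $c>0$. Since $\int^\infty dt/\ell=\infty$, (8.2) forces $\lim\|\chi_\ell r_J\|_2=0$.

The solitons with $j\le J$ and $c_j<v$ contribute $o(1)$ on $x>vt$. Together with (8.3), this proves (c). ∎
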